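\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{thmno}{Theorem}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{remno}{Remarks}
\def\PP{{\mathbb P}}
\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\co{{\mathcal O}}
\def\ce{{\mathcal E}}
\def\cn{{\mathcal N}}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sec}{Sec}

\title{MANIFOLDS OF SMALL DEGREE: THE QUADRATIC RANGE}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $X\subset\PP^n$ be a non-degenerate, linearly normal complex projective manifold of dimension $r$ and degree $d$. Ionescu classified such manifolds for $d\leq n$, up to Fano manifolds with $b_2=1$. For large $r$ we treat the range $d\leq n+\frac12(r-1)(r-6)$: either $X$ is a complete intersection, or it is fibred in complete intersections over a curve. The bound on $d$ is optimal. We also show that, for large $r$, a manifold with $b_2=1$ and $d<r^2$ is a complete intersection. In every dimension, we list the Fano manifolds left undetermined by Ionescu's theorem. The proofs use multisecant lines and the Harder--Narasimhan slopes of the normal bundle.
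\end{abstract}
\maketitle

\section{Introduction}

Consider a connected, non-degenerate, linearly normal complex projective manifold $X\subset\PP^n$, of dimension $r$ and degree $d$. Ionescu \cite{Io} proved that if $d\leq n$, then $X$ either belongs to an explicit list or is a Fano manifold with $b_2=1$. With $r_0=2^{51}$, we shall prove:
\begin{equation*}\begin{split}
&\mbox{\it If $r\geq r_0$ and $d\leq n+\tfrac12(r-1)(r-6)$, then $X$ is a complete}\\
&\mbox{\it intersection or is fibred in complete intersections over a curve.}
\end{split}\tag{$*$}\end{equation*}
The bound on $d$ cannot be raised: the Segre embedding of $\PP^2\times\PP^{r-2}$ exceeds it by one and is of neither kind. In terms of the $\Delta$-genus $\Delta=d+r-n-1$, the hypothesis of \cite{Io} is $\Delta<r$, and that of $(*)$ is
$$\Delta<\binom{r-2}{2}.$$

Two lines of earlier work lead to $(*)$. First, Kwak and Park \cite{KP} extended Ionescu's classification to $d\leq n+2$, and proposed the range $d\leq n+r+1$ as a problem. Second, a manifold whose degree is small compared with its dimension is a complete intersection. Barth and Van de Ven (see \cite{Ba}) obtained a bound of order $r^{1/2}$, and Park \cite{Pa}, building on \cite{BEL}, one of order $r^{2/3}$. Recently Fedorov \cite{Fe} proved the Barth--Ionescu conjecture:
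\begin{equation*}
\mbox{\it If $d<r$, then $X$ is a complete intersection or $\mathbb G(1,4)\subset\PP^9$.}\tag{F}
\end{equation*}
Bounds of order $r^2$ were known in codimension two, by Ran \cite{Ra} and Holme--Schneider \cite{HS}. On the way to $(*)$ we obtain such a bound in every codimension:
\begin{equation*}
\mbox{\it If $r\geq r_0$, $b_2=1$ and $d<r^2$, then $X$ is a complete intersection.}\tag{$**$}
\end{equation*}
Unlike the range of (F), those of $(*)$ and $(**)$ contain manifolds of general type.

Our last result needs no assumption on $r$. It completes Ionescu's classification and, over $\CC$, it contains (F):
\begin{equation*}\begin{split}
&\mbox{\it The manifolds with $d\leq n$ and $b_2=1$ which are not complete}\\
&\mbox{\it intersections can be listed. They all have $r\leq 10$.}
\end{split}\tag{$*\!*\!*$}\end{equation*}

Precise statements are in Section~\ref{S1} and proofs in Section~\ref{S3}. We start from the fact that $d$ is at least the product of the slopes of the normal bundle. From it we deduce that, when $(\log d)^2$ is small compared with $r$, the manifold $X$ is fibred in submanifolds of very small codimension in their linear spans. We then construct the equations of these submanifolds from their multisecant lines. The use of multisecant lines through a general point comes from \cite{Ra}. The plan of descending through complete intersections smooth along $X$ is also followed in \cite{Fe}.

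\section{Statement of the main result}\label{S1}

\begin{thmno}
Let $X\subset\PP^n$ be a connected, non-degenerate, linearly normal complex projective manifold of dimension $r\geq1$ and degree $d$. Put $r_0=2^{51}$.

\smallskip
{\rm (I)} If $r\geq r_0$ and $\Delta<\binom{r-2}{2}$, then either:

{\rm (i)} $X$ is a complete intersection; or

{\rm (ii)} there are a smooth curve $B$, integers $c\geq0$ and $2\leq a_1\leq\dots\leq a_c$, a vector bundle $\ce$ of rank $r+c$ on $B$, and a chain
$$\PP(\ce)=Y_0\supset Y_1\supset\dots\supset Y_c=X$$
in which $Y_i$ is a Cartier divisor on $Y_{i-1}$ of class $a_iL+\pi^*B_i$. Here $\pi:\PP(\ce)\to B$ is the projection, $B_i$ is a divisor on $B$, and the tautological divisor $L$ restricts to the hyperplane class of $X$. Every fibre of $X\to B$ is a complete intersection of type $(a_1,\dots,a_c)$, and the general one is Fano.

\smallskip
{\rm (II)} If $r\geq r_0$, $b_2(X)=1$ and $d<r^2$, then $X$ is a complete intersection.

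\smallskip
{\rm (III)} If $r$ is arbitrary, $b_2(X)=1$ and $d\leq n$, then $X$ is a complete intersection or one of the following:

{\rm (a)} a rational normal curve, $v_2(\PP^2)$ or $v_2(\PP^3)$;

{\rm (b)} a linear section of $\mathbb G(1,4)\subset\PP^9$, with $3\leq r\leq6$;

{\rm (c)} a quadric section of the cone in $\PP^{10}$ over $\mathbb G(1,4)$, with $r=6$;

{\rm (d)} a linear section of the spinor variety $S^{10}\subset\PP^{15}$, with $7\leq r\leq10$;

{\rm (e)} $\mathbb G(1,5)\subset\PP^{14}$.
\end{thmno}

\begin{remno}
(i) In case (I)(ii) all fibres are simply connected, so $\pi_1(X)\simeq\pi_1(B)$. Thus, in the range of (I), $X$ is simply connected if and only if $b_1(X)=0$.

(ii) Every curve $B$ and every type $(a_1,\dots,a_c)$ occur in (I)(ii) once $r$ is large, as one sees from Segre products.

(iii) Parts (I) and (II) need some lower bound on $r$. Both fail for the Cayley plane, which has $r=16$, $n=26$, $d=78$. Our $r_0$ has not been optimized, and we do not determine the best value.
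\end{remno}

\section{Conventions and prerequisites}

Throughout, $X\subset\PP^n$ is a connected non-degenerate complex projective manifold of dimension $r$, codimension $s$, degree $d$ and sectional genus $g$. Linear normality is assumed only where stated; under it, $\Delta=d-s-1$. We write $H$ for the hyperplane class, $K$ for the canonical class, $N$ for the normal bundle and $\langle F\rangle$ for the linear span of $F$. Points of $\PP^n$ are lines in $V=\CC^{n+1}$. The bundle $N(-1)$ is a quotient of $V\otimes\co_X$, and the self-intersection formula gives $c_s(N)=dH^s$.

The degree of a torsion-free sheaf $\mathcal F$ on $X$ is $c_1(\mathcal F)H^{r-1}/d$, so that $\co_X(1)$ has degree one. The \emph{slopes} of $\mathcal F$ are those of its Harder--Narasimhan factors, each repeated according to the rank. A \emph{general curve} is $C=X\cap Z_0$, where $Z_0$ is the intersection of $r-1$ general hypersurfaces of sufficiently high degrees. Degrees on $C$ are divided by $H\cdot C$. By the Mehta--Ramanathan theorem, finitely many given torsion-free sheaves restrict on a general curve to bundles with the same slopes. Tensor products and symmetric powers of semistable bundles are semistable. See \cite{HL} for these facts.

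\begin{thma}[Barth--Larsen; see {\cite[\S3.2]{La}}]
We have $\pi_i(\PP^n,X)=0$ for $i\leq r-s+1$, and $H^i(X,\ZZ)\simeq H^i(\PP^n,\ZZ)$ for $i\leq r-s$. If $r\geq s+2$, then $\Pic(X)=\ZZ H$.
\end{thma}

\begin{thmb}[Zak \cite{Za}]
Either $\Sec X=\PP^n$ or $\dim\Sec X\geq\frac32r+1$. A hyperplane is tangent to $X$ along a set of dimension at most $s-1$.
\end{thmb}

The next statement is the part of adjunction theory that we need. Its hypothesis means that $(K+(r-2)H)H^{r-1}<0$.

\begin{thmc}[see {\cite[Chapter 7]{BS}}, {\cite[\S\S8, 11]{Fj}}]
If $r\geq7$ and $2g-2<d$, then $(X,H)$ is a linear space, a quadric, a cubic, a complete intersection of two quadrics, a scroll or a hyperquadric fibration over a curve, or a scroll over a surface.
\end{thmc}

We also use two elementary facts. First, let $Z_1,\dots,Z_q$ be non-empty and finite over $\PP^n$, with all components of dimension $\geq n-\theta$, where $q\theta\leq n$. Then their fibre product is non-empty, with all components of dimension $\geq n-q\theta$. Second, a locally Cohen--Macaulay subscheme of $\PP^n$ of pure dimension $\geq2$ is a complete intersection if its general hyperplane section is one. Indeed, $H^1$ of all twists of its ideal sheaf then vanishes, so the equations lift.

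\section{Proof of the theorem}\label{S3}

Our first lemma counts sections on the infinitesimal neighbourhoods of a curve. This method goes back to Hartshorne \cite{Ha}; compare \cite{Bo}, and \cite[\S5]{Fe} for a count involving slopes.

\begin{lem}\label{vol}
Let $Z$ be an integral projective variety of dimension $q+1$, $A$ an ample $\mathbb Q$-divisor, and $C$ a smooth connected projective curve in the smooth locus of $Z$. If the slopes $\mu_1,\dots,\mu_q$ of $N_{C/Z}$, computed with the ordinary degree, are positive, then
$$A^{q+1}\,\mu_1\cdots\mu_q\leq(A\cdot C)^{q+1}.$$
\end{lem}

\begin{proof}
We may assume that $A$ is Cartier. Put $a=A\cdot C$. A semistable bundle of slope $\mu$ on $C$ has no sections if $\mu<0$, and otherwise has $h^0$ at most $\mu+1$ times its rank. Filtering by the order of vanishing along $C$ gives
$$h^0(Z,tA)\leq\sum_{j\geq0}h^0\big(C,S^jN_{C/Z}^*(tA)\big)\leq\sum_{\alpha\in\mathbb N^q,\ \alpha\cdot\mu\leq ta}(ta-\alpha\cdot\mu+1).$$
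As $t\to\infty$, the last sum is asymptotic to $(ta)^{q+1}/((q+1)!\,\mu_1\cdots\mu_q)$.
\end{proof}

\begin{cor}\label{prod}
Let $Y\subset\PP^n$ be an integral variety containing $X$ and smooth along $X$. If the slopes $\mu_i$ of $N_{X/Y}$ are positive, then $\deg Y\cdot\prod\mu_i\leq d$.
\end{cor}

\begin{proof}
Apply Lemma~\ref{vol} to a general curve $X\cap Z_0\subset Y\cap Z_0$, with $A=H$.
\end{proof}

In the next two propositions we assume $d\geq2$ and put
$$\lambda=\log_2d,\qquad\gamma=36\lambda^2.$$

\begin{prop}\label{linear}
There is a rational map $x\mapsto\Lambda_x$ from $X$ to a Grassmannian of linear subspaces of $\PP^n$, with image of dimension $\leq\gamma$, such that $x\in\Lambda_x$ and $\dim\Lambda_x\leq r+\gamma$.
\end{prop}

\begin{proof}
\emph{Step 1: a subsheaf $S$ of $V\otimes\co_X$.} The slopes $\nu_i$ of $N(-1)$ are non-negative, and $\prod(1+\nu_i)\leq2^\lambda$ by Corollary~\ref{prod}. So at most $\lambda$ of them exceed $1$. The others have sum at most $\lambda$, since $2^\nu\leq1+\nu$ on $[0,1]$.

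Let $S_0\subset V\otimes\co_X$ be the preimage of the part of $N(-1)$ with slopes $>1$. It contains $\widehat T=\ker(V\otimes\co_X\to N(-1))$. Its rank is $\leq r+1+\lambda$, its degree is $\geq-\lambda$, and its slopes are $\leq0$. Hence the part $S_1\subset S_0$ with slopes $\geq-1/4$ has corank $\leq4\lambda$ and degree $\geq-\lambda$.

The torsion-free sheaf $(V\otimes\co_X)/S_1$ has non-negative slopes and degree $\leq\lambda$. So its part $S/S_1$ with slopes $>1/4$ has rank $\leq4\lambda$. This defines a saturated subsheaf $S\subset V\otimes\co_X$ with
$$\rk S\leq r+1+5\lambda,\qquad-\lambda\leq\deg S\leq0,\qquad\rk\big(\widehat T/(\widehat T\cap S)\big)\leq4\lambda.$$
The slopes of $S$ are $\geq-1/4$, and those of $(V\otimes\co_X)/S$ are $\leq1/4$. Let $\psi:X\dashrightarrow G$ be the map to a Grassmannian defined by $S$. On a general curve $C=X\cap Z_0$, the bundle $\psi^*T_G$ has slopes $\leq1/2$.

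We claim that $d\psi$ has rank at most $32\lambda^2$. If $\deg S=0$, then $\psi$ is constant. Otherwise, embed $G$ in some $\PP^l$ by a power of the Pl\"ucker bundle, chosen so that $h=\deg\psi^*\co(1)$ lies in $[\lambda,2\lambda]$. As $G$ is cut out by quadrics, $\psi^*N_{G/\PP^l}$ has slopes $\leq2h$ on $C$. In Steps 2 and 3 all bundles are restricted to $C$.

\emph{Step 2: the normal bundle of the graph.} The graph of $\psi|_C$ in $Z_0\times\PP^l$ has normal bundle
$$\widetilde N=(T_{\PP^n}\oplus\psi^*T_{\PP^l})/T_X.$$
It has rank $q=s+l$, and contains $\psi^*T_{\PP^l}$ with quotient $N$. So its slopes $\mu_1\geq\dots\geq\mu_q$ satisfy $\mu_i\geq w_i$, where $w_i=h$ for $i\leq l$ and $w_i=1$ for $i>l$.

Put $\tau=(s+1)/(q+1)$. Lemma~\ref{vol}, for the class of bidegree $(\tau,(1-\tau)/h)$ on $Z_0\times\PP^l$, gives
$$\binom{q+1}{s+1}\tau^{s+1}(1-\tau)^l\ \prod_{i=1}^q\frac{\mu_i}{w_i}\leq d.$$
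The factor before the product is the largest term of a binomial distribution with mean $s+1$. By Markov's inequality, the first $2(s+1)$ terms of this distribution have sum at least $1/2$. So the factor is at least $1/(4(s+1))\geq1/(4d)$, and
\begin{equation}\label{logsum}
\sum_{i=1}^q\log_2(\mu_i/w_i)\leq2+2\lambda\leq4\lambda.
\end{equation}

\emph{Step 3: the rank of $d\psi$.} Let $M\subset\widetilde N$ be the part with slopes $>2h$, and $\rho$ its rank. For $i>\rho$ we have $\mu_i-w_i\leq\mu_i\ln(\mu_i/w_i)\leq2h\log_2(\mu_i/w_i)$. By \eqref{logsum},
$$\deg(\widetilde N/M)\leq lh+s-\rho+8h\lambda.$$
Let $T'$ be the preimage of $M$ in $T_{\PP^n}\oplus\psi^*T_{\PP^l}$. The latter bundle has degree $n+1+(l+1)h$, and $T'$ has rank $r+\rho$. Therefore
$$\deg T'(-1)\geq1-8h\lambda.$$
The natural map $\widetilde N\to\psi^*N_{G/\PP^l}$ vanishes on $M$, by comparison of slopes. So the second projection maps $T'$ to $\psi^*T_G$, extending $d\psi$. Let $u$ be the rank of this map. After twisting by $\co(-1)$, its image has degree $\leq-u/2$. Its kernel then has degree $\leq1$, being a subsheaf of the spanned bundle $T_{\PP^n}(-1)$ of degree one. Thus $1-8h\lambda\leq1-u/2$, and $u\leq16h\lambda\leq32\lambda^2$. This proves the claim.

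Finally, let $\Lambda_x$ correspond to $S_x+\CC x\subset V$. On a general fibre of $\psi$, the map $x\mapsto\Lambda_x$ is either constant or given by projection from the fixed space $S_x$. Its rank there is at most $\rk(\widehat T/(\widehat T\cap S))\leq4\lambda$. So its rank on $X$ is at most $32\lambda^2+4\lambda\leq\gamma$. Also $\dim\Lambda_x\leq\rk S\leq r+\gamma$.
\end{proof}

\begin{prop}\label{fibration}
If $r\geq15\gamma$, there are a dense open set $X^0\subset X$ and a smooth proper surjection $X^0\to B^0$ with connected fibres, such that $\dim B^0\leq\gamma$ and each fibre $F$ has codimension at most $7\gamma$ in $\langle F\rangle$.
\end{prop}

\begin{proof}
Let $T$ be the closure of the image of the map in Proposition~\ref{linear}. For $t\in T$, let $W_t\subset X\cap\Lambda_t$ be the fibre over $t$ of the closure of its graph. The $W_t$ cover $X$. Their components have dimension $\geq r-\gamma$, so any two components of $W_t$ meet in $\Lambda_t$, and $W_t$ is connected.

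Since $X$ is smooth, a non-empty intersection $W_t\cap W_{t'}$ has dimension $\geq r-2\gamma$. Suppose that $W_t$ meets both $W_{t'}$ and $W_{t''}$. The two intersections lie in $\Lambda_t$, and $2(r-2\gamma)\geq r+\gamma$, so they meet. Hence $W_{t'}$ meets $W_{t''}$. It follows that two points joined by a chain of the $W_t$ are joined by a chain of length two.

By Campana's theorem \cite[IV.4.16]{Ko}, a dense open subset of $X$ has a proper morphism whose fibres are equivalence classes for the relation ``joined by a chain''. Shrinking the base, we may assume that it is smooth. A fibre $F$ contains some $W_t$, so $f=\dim F\geq r-\gamma\geq14\gamma$.

Each secant line of $F$ lies in a space $\langle\Lambda_t,\Lambda_{t'}\rangle$ with $\dim(\Lambda_t\cap\Lambda_{t'})\geq r-2\gamma$. These spaces have dimension $\leq r+4\gamma$ and depend on at most $2\gamma$ parameters. So
$$\dim\Sec F\leq r+6\gamma\leq f+7\gamma\leq\tfrac32f.$$
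By Theorem B, $\Sec F=\langle F\rangle$.
\end{proof}

We turn to manifolds of small codimension, and assume for the moment that $r\geq s+2$. Call $Y\subset\PP^n$ \emph{admissible} if it is a complete intersection which contains $X$ and is smooth along $X$. We allow $Y=\PP^n$. The singular locus of $Y$ misses $X$, so it has dimension $<s$. Hence $Y$ and its affine cone $\widehat Y$ are integral and normal. If $Y$ has type $(a_1,\dots,a_j)$, put
$$c=s-j,\quad b=\sum(a_i-1),\quad\cn=N_{X/Y},\quad\theta_i=s+b+(i-1)(c-1).$$
If $c\leq1$, then $X$ is a complete intersection by the Grothendieck--Lefschetz theorem. So we assume $c\geq2$, and also $b\leq r$.

For $p\in Y^\circ=\widehat Y\setminus\widehat X$ and $i\geq1$, let $Z_i(p)\subset\PP^{n+i-1}$ be the set of points $(x:t_2:\dots:t_i)$, with $x\in V$, such that
\begin{align*}
f(x+tp)&=0&&\text{for all }f\in I_Y,\\
f(x+tp)&=t(t-t_2)\cdots(t-t_i)\,g_f(t)&&\text{for all }f\in I_X,
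\end{align*}
for suitable polynomials $g_f(t)$. It parametrizes lines in $Y$ through $p$ with $i$ marked points of intersection with $X$. The union of the $Z_i(p)$ is closed in $Y^\circ\times\PP^{n+i-1}$. As $p\notin\widehat X$, no point of $Z_i(p)$ has $x=0$. So $x$ defines a finite map $Z_i(p)\to X$.

The first condition amounts to $\sum a_\nu=b+s-c$ equations. Near any finite set, $X$ is defined in $Y$ by $c$ forms, so the second condition amounts locally to $ic$ further equations. Therefore
\begin{equation}\label{dim}
\text{every component of $Z_i(p)$ has dimension at least $n-\theta_i$.}
\end{equation}

The linear form $f\mapsto g_f(0)$ on $I_X$ kills $I_Y+\mathfrak m_xI_X$. If $f$ is a form of degree $e$, then $g_f(0)$ is a form of degree $e-i$ in $(x,t_2,\dots,t_i)$. We thus obtain a section $\sigma_p$ of the pull-back of $\cn(-i)$ to $Z_i(p)$, depending regularly on $p$. It vanishes exactly where $(x:t_2:\dots:t_i:0)\in Z_{i+1}(p)$.

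The set $Z_1(p)$ is cut out in $X$ by $b$ forms, so it is non-empty. For large $i$, $Z_i(p)$ is empty. Define the \emph{secant order} $m$ of $X$ in $Y$ as the largest $i$ such that $Z_i(p)\neq\emptyset$ for all $p\in Y^\circ$. Let $U\subset Y^\circ$ be the dense open cone on which $Z_{m+1}(p)=\emptyset$, and for $p\in U$ let $X_p\subset X$ be the image of $Z_m(p)$.

For $x\in X_p$, the line $\ell=\langle p,x\rangle$ meets $X$ in a scheme of length exactly $m$, defined by a binary form $\phi_\ell$. At every point of $Z_m(p)$ over $x$ we have
\begin{equation}\label{sigma}
\sigma_p(f)=\phi_\ell(p)\cdot(f|_\ell/\phi_\ell)(x).
\end{equation}
So $\sigma_p$ has a well-defined non-zero value at each point of $X_p$.

\begin{lem}\label{trans}
{\rm (i)} A form $f\in I_X\setminus I_Y$ has degree at least $m$.

{\rm (ii)} If $\deg f=m$ and $\theta_m+c\leq r$, then $Y\cap\{f=0\}$ is admissible.

{\rm (iii)} If $c_c(\cn(-m))=\varepsilon H^c$ and $\theta_m+c\leq n$, then $\varepsilon=0$.
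\end{lem}

\begin{proof}
Choose $p\in U$ with $f(p)\neq0$. On an $m$-secant line through $p$, the non-zero form $f|_\ell$ is divisible by $\phi_\ell$, whence (i).

If $\deg f=m$, then $\sigma_p(f)=f(p)$ by \eqref{sigma}. So the section $df$ of $\cn^*(m)$ has no zero on $X_p$. Its zero locus, if non-empty, has dimension $\geq r-c\geq\theta_m$, and would meet $X_p$ by \eqref{dim}. This gives (ii).

Finally, $\cn(-m)$ has a nowhere vanishing section on $Z_m(p)$, which has dimension $\geq c$ in case (iii).
\end{proof}

\begin{lem}\label{free}
A general normal direction to $X$ in $Y$, at a general point of $X$, is the direction of a line in $Y$ which passes through a point of $U$ and meets $X$ in $m$ reduced points.
\end{lem}

\begin{proof}
Let $\widetilde Y$ be obtained from $Y$ by blowing up $X$ and resolving the singularities. Let $E$ be the exceptional divisor over $X$. The strict transform of an $m$-secant line through a very general point of $Y$ is a free rational curve \cite[II.3.11]{Ko}. It has degree $1$ on $H$ and $m$ on $E$, so its general deformations are again strict transforms of $m$-secant lines through points of $U$. The evaluation map of the family of free deformations is smooth \cite[II.3.5.4]{Ko}. Hence the preimage of $E$ is smooth, the general member is transversal to $E$, and such members meet $E$ in a dense set of points.
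\end{proof}

\begin{lem}\label{slopes}
If $1\leq i\leq m$ and $c\,\theta_i<n$, then all slopes of $\cn$ are at least $i$. Consequently $i^c\leq d$.
\end{lem}

\begin{proof}
Let $Q$ be a torsion-free quotient of $\cn$ of rank $q>0$. By Theorem A, $\det Q=\co_X(e)$ for some $e$. By Lemma~\ref{free}, through a general $x\in X$ there are $q$ lines as in that lemma whose directions give a basis of $Q_x$. On each of them choose a point $p_\nu\notin X$, and mark $i$ points of $X$, starting with $x$.

This gives a point of $Z_i(p_1)\times_X\dots\times_XZ_i(p_q)$ at which each $\sigma_{p_\nu}$ is a non-zero multiple of the direction of the corresponding line. A component through this point is complete and finite over $X$, and has dimension $\geq n-q\theta_i>0$. On it, $\sigma_{p_1}\wedge\dots\wedge\sigma_{p_q}$ induces a non-zero section of $\co(e-qi)$. So $e\geq qi$. The last assertion follows from Corollary~\ref{prod}.
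\end{proof}

The following converse to Lemma~\ref{trans}(i) is our source of equations.

\begin{prop}\label{key}
If $(2c+4)\theta_m\leq n$, there is a form of degree $m$ in $I_X\setminus I_Y$.
\end{prop}

\begin{proof}
Take at most $c+1$ points of $U$. The corresponding sets $X_p$ have a common point. Consider the locus in their intersection where the $\sigma_p$ satisfy a given linear relation with constant coefficients. It is the image, under a finite map, of the zero locus of a section of $\cn(-m)$ on the fibre product of the $Z_m(p)$. So it is closed and, if non-empty, has dimension at least $n-(c+1)\theta_m-c\geq n/2$. Hence
\begin{equation}\label{meet}
\text{any two non-empty loci of this kind meet.}
\end{equation}

Choose $p_1,\dots,p_q\in U$, with $q\leq c$ as large as possible, such that $\sigma_{p_1},\dots,\sigma_{p_q}$ are linearly independent at every point of $W=\bigcap X_{p_i}$. We have $q\geq1$. By maximality, for each $p\in U$ there is $u\in\CC^q$ such that
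$$T(p,u)=\Big\{x\in W\cap X_p:\ \sigma_p=\sum u_i\sigma_{p_i}\text{ at }x\Big\}$$
is non-empty. By \eqref{meet} and the independence of the $\sigma_{p_i}$, this $u$ is unique. Call it $\Phi(p)$. Note that $\Phi(p_1)=(1,0,\dots,0)$.

We show that $\Phi$ is polynomial. As $p$ ranges over $Y^\circ$, consider the points of $Z_m(p)\times_XZ_m(p_1)\times_X\dots\times_XZ_m(p_q)$ where $\sigma_p$ lies in the subbundle spanned by the $\sigma_{p_i}$. They form a closed set, proper over $Y^\circ$, on which the coefficients $u_i$ are regular functions. Its image in $Y^\circ\times\CC^q$ is finite over $Y^\circ$, and over $U$ it is the graph of $\Phi$. The component dominating the normal variety $Y^\circ$ is finite and birational over it, hence isomorphic to it. So $\Phi$ extends to $Y^\circ$. Since $c\geq2$, it extends to a regular map $\widehat Y\to\CC^q$.

Let $p,p'\in U$ lie over the same $m$-secant line $\ell\subset Y$, and put $\chi=\phi_\ell(p')/\phi_\ell(p)$. By \eqref{sigma}, the locus in $X_p\cap X_{p'}$ where $\sigma_{p'}=\chi\sigma_p$ contains $X\cap\ell$. By \eqref{meet}, it meets $T(p,\Phi(p))$. A common point lies in $T(p',\chi\Phi(p))$, so $\Phi(p')=\chi\Phi(p)$.

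Thus $\Phi$ is homogeneous of degree $m$, and its restriction to $\ell$ is a constant vector times $\phi_\ell$. In particular it vanishes on $X\cap\ell$. These points are dense in $X$ by Lemma~\ref{free}. The first coordinate of $\Phi$ is the required form.
\end{proof}

For $c=2$ we adapt to $Y$ the arguments used in $\PP^n$ by Ran \cite{Ra} and Holme--Schneider \cite{HS}.

\begin{prop}\label{two}
Let $Y$ be admissible with $c=2$. If $r\geq2000$, $b+s\leq r/4$ and $d<r^2$, then $X$ is a complete intersection.
\end{prop}

\begin{proof}
By Theorem A, $c(\cn)=1+\nu H+\delta H^2=(1+\alpha H)(1+\beta H)$, with $\nu,\delta\in\ZZ$ and $\alpha,\beta\in\CC$. The self-intersection formula gives $\delta=d/\deg Y$. Lemma~\ref{slopes}, with $i=1$, gives $\nu>0$.

Suppose that $\alpha$ is not real, say $\operatorname{Im}\alpha>0$. The bundle $\cn(b-1)$ is a quotient of $\bigwedge^{s-1}(N(-1))$, so it is spanned. Write $\alpha+b-1=Re^{i\vartheta}$, with $0<\vartheta<\pi$ and $0<R\leq2r$. The non-negativity of the Segre classes says that $\sin((j+1)\vartheta)\geq0$ for $0\leq j\leq r$. So $(r+1)\vartheta\leq\pi$ and $\operatorname{Im}\alpha<2\pi$. Hence $D=\nu^2-4\delta$ satisfies $-160<D<0$. The Jacobi symbol of $D$ modulo $4|D|-1$ is $-1$, so $D$ is a non-residue modulo some odd prime $p<640$.

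By Theorem A, a linear embedding $\PP^{p+1}\to\PP^n$ is homotopic to a map into $X$. The pull-back of $\cn$ is a topological bundle with Chern character $(1+\xi)^\alpha+(1+\xi)^\beta$, where $\xi=e^H-1$. Chern characters on projective space are integral polynomials in $\xi$. So $\binom{\alpha}{j}+\binom{\beta}{j}\in\ZZ$ for $j\leq p+1$; these are Schwarzenberger's conditions.

Now $\ZZ_p[\alpha]$ has residue field $\mathbb F_{p^2}$, and the residue of $\alpha$ is not in $\mathbb F_p$. So $u=p\binom{\alpha}{p}$ is a unit, and $p\binom{\alpha}{p+1}\equiv u\alpha$ modulo $p$. The conditions for $j=p,p+1$ show that the trace $\mathbb F_{p^2}\to\mathbb F_p$ vanishes on the basis $u,u\alpha$. This is absurd.

So we may assume $0<\alpha\leq\beta$, and then $\alpha\leq\sqrt\delta$. If $s=2$, then $Y=\PP^n$ and $\alpha<r$. If $s\geq3$, then $\alpha<r/\sqrt2$. In that case we replace $X\subset Y$ by their sections with a general $\PP^r$, keeping the numerical value of $r$; it is enough to treat these sections. In both cases $Y$ is now smooth. Serre's construction gives a rank two bundle $E$ on $Y$, with $c(E)=1+\nu H+\delta H^2$, and an exact sequence
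$$0\longrightarrow\co_Y(-\nu)\longrightarrow E^*\longrightarrow\mathcal I_{X/Y}\longrightarrow0.$$
The bundle $E$ is not slope-stable. For $\nu^2>4\delta$ this is Bogomolov's inequality. For $\nu^2=4\delta$, a stable $E$ would be projectively flat \cite{UY}, which is impossible as $Y$ is simply connected.

So the least $e$ with $H^0(E^*(e))\neq0$ satisfies $e\leq\nu/2$. The zero locus of a non-zero section of $E^*(e)$ is empty or of codimension two, and has class $(e-\alpha)(e-\beta)H^2$. It follows that $e\leq\alpha$. As $e<\nu$, the section gives a form of degree $e$ in $I_X\setminus I_Y$. By Lemma~\ref{trans}(i), $m\leq e\leq\alpha$.

The bounds on $\alpha$ show that $\theta_m+2=s+b+m+1$ does not exceed the dimension of the ambient projective space. Lemma~\ref{trans}(iii) gives $(\alpha-m)(\beta-m)=0$, so $m=e=\alpha$. The section therefore vanishes nowhere, and $E$ is an extension of line bundles. It splits, and $X$ is a complete intersection.
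\end{proof}

\begin{prop}\label{small}
If $r\geq2^{50}$, $r\geq8s^2$ and $d<r^2$, then $X$ is a complete intersection.
\end{prop}

\begin{proof}
The case $s\leq1$ is clear, and $s=2$ is covered by Proposition~\ref{two}. Let $s\geq3$.

Let $Y$ be admissible with $c\geq3$, put $M=\lfloor d^{1/c}\rfloor+1$, and suppose that
\begin{equation}\label{room}
4c\,\theta_M\leq r.
\end{equation}
Lemma~\ref{slopes} gives $m<M$. By Proposition~\ref{key} and Lemma~\ref{trans}(ii), a form of degree $m\leq d^{1/c}$ cuts out a smaller admissible variety in $Y$.

If $s>\log_2d$, take $Y=\PP^n$. Then $M=2$, $\theta_M<2s$, and \eqref{room} holds. We obtain a hyperplane containing $X$, a contradiction. So $s<2\log_2r$.

Now, as long as $c\geq3$ and all $a_i\leq r^{2/3}$, we have $\theta_M\leq2sr^{2/3}$. Then \eqref{room} holds, because $32(\log_2r)^2\leq r^{1/3}$ for $r\geq2^{50}$. The new form again has degree $\leq r^{2/3}$. Starting from $\PP^n$, we reach an admissible $Y$ with $c=2$ and $b+s\leq2sr^{2/3}\leq r/4$. Proposition~\ref{two} applies.
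\end{proof}

The next lemma will bound the dimension of the base in Proposition~\ref{fibration}.

\begin{lem}\label{degree}
Let $F\subset X$ be a connected submanifold of codimension $e\geq1$ with trivial normal bundle, and let $c$ be its codimension in $\langle F\rangle$.

{\rm (i)} If $r'=r-c-e+1\geq e$, then $d\geq\binom{r'}{e}\deg F$.

{\rm (ii)} If $e=2$, $c=0$ and $X$ is linearly normal, then $\Delta\geq\binom{r-2}{2}$.
\end{lem}

\begin{proof}
(i) Put $\Lambda=\langle F\rangle$, and consider the map $\co_F^{\oplus e}=N_{F/X}\to N_{\Lambda/\PP^n}|_F$. On the locus where it kills a given non-zero $v\in\CC^e$, the bundle $N_{F/\Lambda}$ has a nowhere vanishing section. Since $c_c(N_{F/\Lambda})=\deg F\cdot H^c$, this locus has dimension $<c$. So the map is injective on fibres outside a set of dimension $\leq c+e-2$.

Cut with $c+e-1$ general hyperplanes. We get $F'\subset X'$, with $\dim X'=r'$, such that linear forms vanishing on $F'$ span $N^*_{F'/X'}(1)$. As $r'=\dim F'+e$, so do $r'$ general such forms. Then $F'$ is a connected component of the scheme which they cut out in $X'$. Its contribution to the intersection number $d$ is $\int_{F'}(1+H)^{r'}=\binom{r'}{e}\deg F$, and the other contributions are non-negative \cite[\S\S9.1, 12.2]{Fu}.

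(ii) On the blow-up of $X$ along $F$, with exceptional divisor $E$, the class $D=H-E$ is spanned. Projection from $F$ maps the blow-up onto a non-degenerate variety in $\PP^{s+1}$, say of dimension $u$. We have $D^iH^{r-i}=d-\binom i2$ for $i\leq r$. Since $D^r\geq0$, we get $D^{r-1}H>0$, so $u\geq r-1$. The number $D^uH^{r-u}$ is at least the degree of the image, hence at least $s+2-u$. Therefore
$$\Delta=d-s-1\geq\binom u2-u+1=\binom{u-1}{2}\geq\binom{r-2}{2}.\qedhere$$
\end{proof}

\begin{prop}\label{curve}
Let $\varphi:X\to B$ be a morphism with connected fibres onto a smooth curve. Let $c$ be the codimension of a general fibre $F$ in $\langle F\rangle$. If $r\geq r_0$, $r\geq16c^2$ and $\deg F\leq2r$, then all fibres are complete intersections of the same type, and there is a chain as in {\rm (I)(ii)}.
\end{prop}

\begin{proof}
The spans of the general fibres define a morphism from $B$ to a Grassmannian. This gives a bundle $P=\PP(\ce)\subset B\times\PP^n$, with $\ce$ of rank $r+c$, which contains $X$. We may assume $c\geq1$.

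Let $F_0$ be any scheme-theoretic fibre of $\varphi$. On its singular locus, the differential of $\pi:P\to B$ is a nowhere vanishing section of $N_{X/P}^*$. On the other hand, $c_c(N_{X/P})=[X]|_X$ restricts to $\deg F\cdot H^c$ on $F_0$. So this singular locus has dimension $<c$.

The section of $F_0$ by $c$ general hyperplanes is therefore smooth. It has dimension $r-1-c\geq r/2$ and lies in $\PP^{r-1}$, so it is connected. By Proposition~\ref{small}, applied in its span, it is a complete intersection. Hence so is $F_0$.

Thus $H^1(F_0,\co(t))=0$ for all $t$ and all fibres. So $\varphi_*\co_X(t)$ is locally free and commutes with base change. All fibres then have the same Hilbert function, and hence the same type $a_1\leq\dots\leq a_c$, with $a_1\geq2$.

Suppose that $Y_{i-1}\supset X$ has been constructed, flat over $B$, and that each of its fibres is defined by $i-1$ members, of degrees $a_1,\dots,a_{i-1}$, of a minimal system of equations for the fibre of $X$. Then $\pi_*\co_{Y_{i-1}}(a_i)\to\varphi_*\co_X(a_i)$ is a surjection of vector bundles with non-zero kernel. Choose a line subbundle $\co_B(-B_i)$ of the kernel. On each fibre it gives one more member of a minimal system of equations, because the two ideals agree in degrees $<a_i$. So it defines a relative Cartier divisor $Y_i\subset Y_{i-1}$ of class $a_iL+\pi^*B_i$. Finally, $Y_c$ and $X$ are flat over $B$ with the same fibres, so they coincide.
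\end{proof}

For Fano manifolds, equations can be found by counting sections, and no large constant is needed.

\begin{prop}\label{fano}
Assume that $-K=(r+1-k)H$ with $k\geq1$ and $r\geq2k+s$. Then $X$ is a complete intersection.
\end{prop}

\begin{proof}
We have $\Pic(X)=\ZZ H$ and $\det N(-1)=\co_X(k)$. The index exceeds $(r+1)/2$, so $X$ is covered by lines, by Mori's theorem.

We first show that $s\leq k$, by an argument from \cite[Lemma 1.3]{Fe}. The anticanonical class of $\PP(N(-1))$ is $(r+1-2k)H+s\zeta$, where $\zeta$ is the tautological class, and it is ample. If $\zeta$ were not ample, it would vanish on an extremal ray of length $\geq r+1-2k$. By the Ionescu--Wi\'sniewski inequality, the contraction of this ray would have a fibre of dimension $\geq r-2k\geq s$. Such a fibre lies in the contact locus of one hyperplane, against Theorem B. So $N(-1)$ is ample, and restricting to a line gives $s\leq k$.

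Hence $r\geq3s$, and by Theorem A we can write $c(N)=\prod_{j=1}^s(1+\alpha_jH)$ with $\alpha_j\in\CC$. We show that the $\alpha_j$ are integers. Let $\mathcal L\subset\PP^{r-1}$ be a component of the variety of lines through a general point of $X$. It is smooth of dimension $r-1-k$. Let $z$ be its hyperplane class. The universal line is $\PP(\co\oplus\co(z))$, with tautological class $H$.

On each line, $N(-2)$ has splitting degrees $\geq-1$. So its direct image on $\mathcal L$ is a vector bundle $\mathcal G$ of rank $k$, and its higher direct image vanishes. By Grothendieck--Riemann--Roch,
$$\operatorname{ch}\mathcal G=\sum_{j=1}^s\frac{e^{(\alpha_j-1)z}-1}{e^z-1}.$$
In particular $c(\mathcal G)=\prod_{i=1}^k(1+\beta_iz)$ for some $\beta_i\in\CC$. Regard the formula as an identity of power series modulo $z^{r-k}$ and multiply by $e^z-1$. We find that the two multisets
$$\{\beta_1+1,\dots,\beta_k+1,0,\dots,0\},\qquad\{\beta_1,\dots,\beta_k,\alpha_1-1,\dots,\alpha_s-1\},$$
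each of size $k+s$, have the same power sums up to order $r-k\geq k+s$. So they are equal. Counting the integers in each shows that all $\alpha_j$ are integers. The Chern classes of $N(-1)$ are non-negative, so we may order them as $1\leq\alpha_1\leq\dots\leq\alpha_s$.

The self-intersection formula gives $d=\prod\alpha_j$. As in \cite[\S4]{Fe}, Riemann--Roch and Kodaira vanishing show that $h^0(\co_X(t))$ is the same as for a complete intersection of type $(\alpha_1,\dots,\alpha_s)$. Let $Y$ be admissible of type $(\alpha_1,\dots,\alpha_j)$, with $c=s-j\geq2$. Then $h^0(\co_Y(\alpha_{j+1}))>h^0(\co_X(\alpha_{j+1}))$, so there is $f\in I_X\setminus I_Y$ of degree $\alpha_{j+1}$. Hence $m\leq\alpha_{j+1}$.

Since $\sum(\alpha_i-1)=k$, we get $\theta_m+c\leq k+2s\leq r$. Lemma~\ref{trans}(iii) gives $\prod_{i>j}(\alpha_i-m)=0$, so $m=\alpha_{j+1}$. By Lemma~\ref{trans}(ii), $Y\cap\{f=0\}$ is admissible. By induction we reach $c=1$.
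\end{proof}

We can now prove the three parts of the theorem.

\begin{proof}[Proof of {\rm (II)}]
Let $r\geq r_0$ and $2\leq d<r^2$. Then $7\gamma<1008(\log_2r)^2\leq\sqrt r/4$, so Proposition~\ref{fibration} applies. Let $F$ be a general fibre, $c$ its codimension in $\langle F\rangle$, and $e=\dim B^0$. We have
\begin{equation}\label{ce}
c\leq\sqrt r/4,\qquad e\leq\sqrt r/4.
\end{equation}
If $e=0$, then $X=F$ is a complete intersection by Proposition~\ref{small}. If $e>0$, the closure of the preimage of a prime divisor of $B^0$ is an effective divisor disjoint from $F$. It is not ample, so $b_2(X)\geq2$.
\end{proof}

\begin{proof}[Proof of {\rm (I)}]
Assume first that $d>2\Delta$. A linear curve section $C$ has $h^0(\co_C(1))\geq d-\Delta+1>d/2+1$. By Clifford's theorem $\co_C(1)$ is non-special, so $g\leq\Delta$ and Theorem C applies. A scroll over a surface is excluded by Lemma~\ref{degree}(ii). Scrolls and hyperquadric fibrations over a curve belong to case (ii), by Proposition~\ref{curve}. The remaining manifolds belong to case (i).

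Assume now that $d\leq2\Delta$, so that $d<(r-2)(r-3)$. We keep the notation of the proof of (II), and \eqref{ce} holds. If $e=0$, we are in case (i). If $e\geq3$, or if $e=2$ and $\deg F\geq3$, Lemma~\ref{degree}(i) gives $d>r^2$, which is false. If $e=2$ and $\deg F=2$, then $c=1$ and the same lemma gives $d\geq(r-2)(r-3)$, again false. The case $e=2$, $\deg F=1$ is excluded by Lemma~\ref{degree}(ii).

There remains $e=1$. The fibration extends to a morphism from $X$ to a smooth projective curve, since a point of indeterminacy would lie on all the general fibres, and these are disjoint. By Lemma~\ref{degree}(i), $\deg F\leq d/(r-c)<2r$, so Proposition~\ref{curve} applies. If $c\leq1$, then $\deg F<r$. If $c\geq2$, then $\sum(a_i-1)\leq\frac12\prod a_i<r$. In either case $F$ is Fano, and we are in case (ii).
\end{proof}

\begin{proof}[Proof of {\rm (III)}]
By \cite{Io}, $X$ is Fano. If $\Delta\leq1$, the classification recalled in \cite[Theorems A and B]{Io} gives a complete intersection, (a) or (b). Let $\Delta\geq2$. The last part of the proof in \cite{Io} shows that $r\leq s+1$ would force $b_2\geq2$. So $r\geq s+2$, $\Pic(X)=\ZZ H$, and $-K=(r+1-k)H$ with $k\geq3$.

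If $k=3$, Mukai's classification \cite{Mu} gives a complete intersection, (c), (d) or (e); see also \cite[\S2]{Pa}. Fano manifolds with $s=2$ and $r\geq4$ are complete intersections \cite{BC}. So let $k\geq4$ and $s\geq3$. By Proposition~\ref{fano} we may assume $r<2k+s$.

A linear section of dimension $k-1$ has trivial canonical class. Harris's bound on the geometric genus \cite{Hr} then gives $d\geq(k-1)s+2$. Thus
$$(k-2)s+2\leq d-s\leq r\leq2k+s-1,$$
and $(k-3)(s-2)\leq3$. So either $k=4$ and $s\leq5$, or $k\in\{5,6\}$ and $s=3$.

By Kodaira vanishing, the ring $\bigoplus_tH^0(\co_X(t))$ is Gorenstein. Its $h$-vector $(h_0,\dots,h_k)=(1,s,h_2,\dots,s,1)$ is symmetric and non-negative, with sum $d$. If $k=4$, then $d=2s+2+h_2$ and $h_2\leq5$. If $k\geq5$, then $8+2h_2\leq d\leq17$ and $h_2\leq4$. The number $q$ of independent quadrics containing $X$ satisfies
$$q\geq\binom{s+1}{2}-h_2\geq1.$$

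Suppose that $r\geq3s-1$. By Theorem B and Lemma~\ref{trans}(i), the secant order of $X$ in $\PP^n$ is $2$. By Lemma~\ref{trans}(ii), every quadric containing $X$ is smooth along $X$. So the differentials of the $q$ quadrics are independent at each point of $X$, and $q\leq s$. Every component of their intersection $Y$ meets $X$, so $Y$ is admissible. If $q\geq s-1$, then $X$ is a complete intersection. The only other possibility is $s=3$, $k=4$, $h_2=5$, $q=1$ and $d=13$. But then $c_2(N_{X/Y})=\delta H^2$ with $\delta\in\ZZ$, and $d=2\delta$ is even, a contradiction.

Suppose finally that $r\leq3s-2$. Then $k=4$, $s\in\{4,5\}$, and $s+2+h_2\leq r$ gives $h_2\leq\min(5,2s-4)\leq s$. So $q\geq\binom s2$, while $d\geq2s+3$. By Castelnuovo's lemma, the quadrics containing $X$ cut out a rational normal curve in a general $\PP^s$. Hence $X$ lies on an $(r+1)$-fold of minimal degree, and so on a quadric of rank $3$ or $4$. We get a relation $x_0x_1=x_2x_3$ on $X$ between linear forms, where $x_0$ is proportional to neither $x_2$ nor $x_3$. This is impossible, because $\Pic(X)=\ZZ H$ makes every hyperplane section a prime divisor.
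\end{proof}

\end{document}
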